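\documentclass[10pt,a4paper]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\brho}{\bar\rho}
\newcommand{\tnu}{\tilde\nu}
\newcommand{\tU}{\tilde U}
\newcommand{\tM}{\tilde M}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dsp}{\displaystyle}

\title{Large time behavior of the gravitational Vlasov--Poisson system with or without a point mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

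\begin{document}

\maketitle

\begin{abstract}
We describe the large time behavior of the three-dimensional gravitational Vlasov--Poisson system, for data made of a bounded density and possibly a Dirac mass, with no smallness or symmetry assumption. The distribution of $x/t$ always converges. The potential wells travel with the atoms of the limit, and the matter outside the wells obeys Hubble's law $v\simeq x/t$ in time average. When the energy is conserved, the time average of the potential energy either has a nonzero limit or decays at least like $t^{-2/3}$, up to a logarithm. We also prove that any number of rapidly receding ground state galaxies is stable for all later times. These results come from a new family of almost monotone quantities.
\end{abstract}

\section{Introduction}

This article is concerned with the fate of a self-gravitating cloud of arbitrary size and shape, which may contain a point mass. We consider the system
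\begin{equation}\label{VP}
\begin{cases}
\partial_t f+v\cdot\nabla_x f+\nabla_x\phi\cdot\nabla_v f=0,\\[0.5em]
\dsp \phi(t,x)=\int_{\R^3}\frac{\rho(t,y)}{|x-y|}\,dy+\frac{\alpha}{|x-\xi(t)|},\qquad \rho(t,x)=\int_{\R^3}f(t,x,v)\,dv.
\end{cases}
\end{equation}
Here $f\ge0$ is the density of stars, and $\phi\ge0$ is the depth of the gravitational potential. The point mass $\alpha\ge0$ has position $\xi$ and velocity $\eta$, with
\begin{equation}\label{ODE}
\dot\xi=\eta,\qquad \dot\eta=\int_{\R^3}\frac{y-\xi}{|y-\xi|^3}\,\rho(t,y)\,dy.
\end{equation}
When $\alpha=0$ we discard $\xi$, and \eqref{VP} is the usual equation of stellar dynamics. To our knowledge, the three theorems below are new already in that case.

We set $\bar f_t=f(t)\,dx\,dv+\alpha\,\delta_{(\xi(t),\eta(t))}$. We denote by $\brho_t$ the spatial marginal of $\bar f_t$, by $j_t$ that of $v\bar f_t$, and by $M>0$ the total mass. The kinetic energy and the opposite of the potential energy are
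\[
\cK(t)=\frac12\int|v|^2\,d\bar f_t,\qquad
\cW(t)=\frac12\iint_{x\ne y}\frac{d\brho_t(x)\,d\brho_t(y)}{|x-y|}.
\]
The integral in \eqref{ODE} may diverge even if the energy is finite. We therefore express Newton's law through the balance of total momentum.

\begin{definition}\label{def:sol}
A \emph{weak solution} is a couple $(f,\xi)$, with $0\le f\in L^\infty(\R_+,L^1\cap L^\infty(\R^6))$ narrowly continuous in time, $\xi\in C^1(\R_+)$, $\eta=\dot\xi$ and $\int|x|^2d\brho_0<\infty$, with the following two properties. First, \eqref{VP} holds in the sense of distributions. Secondly, there is a measurable family of symmetric matrix-valued measures $\Pi_t$ on $\R^3$ such that
\begin{equation}\label{Pi}
\Pi_t\ \ge\ \int v\otimes v\ \bar f_t(\cdot,dv),\qquad \sup_{t\ge0}\,\tr\Pi_t(\R^3)<\infty,
\end{equation}
and such that, for all test functions $\psi(x)$ and test vector fields $w(x)$,
\begin{align}
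\frac{d}{dt}\int\psi\,d\brho_t&=\int\nabla\psi\cdot dj_t,\label{mass}\\
\frac{d}{dt}\int w\cdot dj_t&=\int\nabla w:d\Pi_t-\frac12\iint_{x\neq y}\frac{(w(x)-w(y))\cdot(x-y)}{|x-y|^3}\,d\brho_t(x)\,d\brho_t(y).\label{mom}
\end{align}
The solution is \emph{conservative} if the first inequality in \eqref{Pi} is an equality and the energy $\cH=\cK-\cW$ is constant.
\end{definition}

For $\alpha=0$ and $f_0\in C^1_c(\R^6)$, the global classical solution of \cite{Pf,LP,Sch} is a conservative weak solution. For every $\alpha\ge0$, weak solutions exist as soon as $f_0\in L^1\cap L^\infty$ and $\int(|x|^2+|v|^2)f_0<\infty$, whatever the behavior of $f_0$ near the point mass (Proposition \ref{prop:exist}).

Let $\mu_t$ be the image of $\brho_t$ by $x\mapsto x/t$. For $\delta>0$, we define the \emph{wells} of depth $\delta$ by
\[
\Omega_\delta(t)=\{x\in\R^3:\ \phi(t,x)>\delta\}.
\]
Our main result is the following.

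\begin{theorem}\label{thm:main}
Let $(f,\xi)$ be any weak solution.
\begin{itemize}
\item[(i)] As $t\to\infty$, $\mu_t$ converges narrowly to a measure $\mu_\infty$ of mass $M$. If $\alpha>0$, then $\xi(t)/t$ converges to an atom of $\mu_\infty$.
\item[(ii)] The limit $\Lambda=\lim_{t\to\infty}t^{-2}\int|x|^2d\brho_t$ exists, and
\begin{equation}\label{variance}
\int|x|^2\,d\brho_t\le\Lambda t^2+C\,t^{4/3}\log^2t,\qquad t\ge2.
\end{equation}
\item[(iii)] For each $\delta>0$, the set $\Omega_\delta(t)$ is covered by a family of balls whose number and radius are bounded independently of $t$. There is a finite set $A_\delta$ of atoms of $\mu_\infty$ such that, for every $\kappa>0$ and all large $t$, $\Omega_\delta(t)\subset\bigcup_{v\in A_\delta}B(tv,\kappa t)$. Outside the wells,
\begin{equation}\label{hubble}
\lim_{\delta\to0}\ \limsup_{T\to\infty}\ \frac1T\int_1^T\!\!\iint_{x\notin\Omega_\delta(t)}\Big|v-\frac xt\Big|^2f(t,x,v)\,dx\,dv\,dt=0 .
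\end{equation}
\end{itemize}
\end{theorem}

Every solution thus splits into lumps of bounded size, located along fixed rays $x\simeq tv$, and a cold background in free expansion. By (ii), the root mean square radius of the cloud is either equivalent to a positive multiple of $t$, or $O(t^{2/3}\log t)$. No intermediate growth is possible.

To state the next two results we write $\cW(F)$ for the quantity $\cW$ associated with a density $F(x,v)$ alone. By scaling, there is a universal constant $c_*\in(0,\infty)$ such that
\begin{equation}\label{ground}
\inf\Big\{\frac12\iint|v|^2F-\cW(F):\ 0\le F\le1,\ \iint F=m\Big\}=-c_*m^{7/3}.
\end{equation}
The minimizers are stationary galaxies, see \cite{DSS}. We define the \emph{internal energy} of a solution by
\[
\cE(t)=\frac12\int\Big|v-\frac xt\Big|^2d\bar f_t-\cW(t).
\]

\begin{theorem}\label{thm:virial}
Let $(f,\xi)$ be a conservative weak solution, and let $\cB=\Lambda/2-\cH$. Then $\cB\ge0$, and
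\begin{equation}\label{virialthm}
\lim_{t\to\infty}\cE(t)=-\cB,\qquad \lim_{T\to\infty}\frac1T\int_0^T\cW(t)\,dt=2\cB .
\end{equation}
\begin{itemize}
\item[(i)] If $\cB>0$, then $\liminf_{t\to\infty}\cW(t)\ge\cB$ and $\mu_\infty$ has an atom. If moreover $\alpha=0$ and $f\le1$, then $\cB\le c_*\sum_v\mu_\infty(\{v\})^{7/3}$.
\item[(ii)] If $\cB=0$, then
\begin{equation}\label{decay}
\frac1T\int_0^T\cW(t)\,dt\le C\,T^{-2/3}\log^2T,\qquad T\ge2.
\end{equation}
If moreover the solution is classical, with characteristics $(X,V)$, there is $V_\infty\in L^2(\bar f_0)$ such that $\|X(t)-tV_\infty\|_{L^2(\bar f_0)}\le C\,t^{2/3}\log t$ for $t\ge2$, and $\cH=\frac12\int|v|^2d\mu_\infty$.
\end{itemize}
\end{theorem}

Our last result shows that $\mu_\infty$ can have arbitrarily many atoms, and that this is a stable behavior. We say that $F$ is a \emph{$\theta$-galaxy with parameters $(m,u)$} if $0\le F\le1$ and
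\[
\Big|\iint F-m\Big|\le\theta,\qquad \frac12\iint|v-u|^2F-\cW(F)\le-c_*m^{7/3}+\theta .
\]

\begin{theorem}\label{thm:multi}
Let $\alpha=0$, $m_1,\dots,m_n>0$, and $L=13\,c_*^{1/2}(m_1+\dots+m_n)^{2/3}$. Let $v_1,\dots,v_n\in\R^3$ satisfy $|e_0\cdot(v_i-v_j)|\ge L$ for all $i\ne j$ and some unit vector $e_0$. For every $\theta\in(0,L/2)$ there is $\theta_0>0$ with the following property.

Let $f$ be a classical solution such that $f(T)=f_1+\dots+f_n$ at some time $T\ge1/\theta_0$, where $f_j\in C^1_c$ is a $\theta_0$-galaxy with parameters $(m_j,v_j)$, supported in $\{|x-Tv_j|\le\theta_0T\}$. Then for all $t\ge T$ and all $j$, the restriction of $f(t)$ to $\{|x-tv_j|\le\theta t\}$ is a $\theta$-galaxy with parameters $(m_j,v_j)$. Moreover $\mu_\infty$ has an atom of mass at least $m_j-\theta$ within distance $\theta$ of $v_j$.
\end{theorem}

Such data exist: take smooth compactly supported almost minimizers of \eqref{ground}, give them the velocities $v_j$, and place them at $Tv_j$ with $T$ large.

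\begin{remark}
The proofs of Theorem \ref{thm:main} and of \eqref{decay} use the Vlasov equation and the boundedness of $f$ only through \eqref{Pi}--\eqref{mom} and a bound on $\|\rho(t)\|_{L^{5/3}}$. They therefore apply to the expanding homogeneous balls of Kurth \cite{Ku}. The one with zero energy has a radius of order $t^{2/3}$. In this slightly larger class, the powers in \eqref{variance} and \eqref{decay} are thus optimal.
\end{remark}

\medskip

The Vlasov--Poisson system with point charges was introduced in \cite{CM} and solved in three dimensions, in the repulsive case, in \cite{MMP}. Desvillettes, Miot and Saffirio \cite{DMS} allowed the plasma to reach the charge and obtained polynomial bounds on the moments; the most recent improvement is due to Wang \cite{W3}. The gravitational case and the large time estimates are two of the main questions raised in \cite{DMS}, and they are our starting point.

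With repulsive forces, large solutions are known to disperse. This follows from the identities of Illner and Rein \cite{IR} and Perthame \cite{Pe}; see \cite{W2} for the boundedness of the velocities. With attractive forces these identities give no decay, and the known descriptions of the dynamics are perturbative. Small solutions scatter with a logarithmic correction \cite{BD,IPWW}. So does a small gas on unbounded orbits around a point mass \cite{KW} (see \cite{PWY} for a repulsive charge). A single galaxy is orbitally stable under natural assumptions \cite{GR,DSS,LMR}. For general data, Dolbeault, S\'anchez and Soler \cite{DSS} showed that the variance is of order $t^2$ if the energy in the center of mass frame is positive, and that $\cW$ is bounded below if it is negative. Several notions of dispersion are compared in \cite{CCSS}. We know of no earlier convergence result that covers all solutions, even for the time average of $\cW$.

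The situation is different for finitely many bodies. Marchal and Saari \cite{MS} proved that a global solution of the $N$-body problem which expands at most linearly satisfies $x_i(t)=tv_i+O(t^{2/3})$, and Derezi\'nski \cite{De} obtained asymptotic velocities for general pair potentials. Theorems \ref{thm:main} and \ref{thm:virial} are kinetic counterparts of these results, whose proofs rely on the finiteness of the set of cluster decompositions. Theorem \ref{thm:multi} is the counterpart of the stability of sums of solitary waves, proved by Martel, Merle and Tsai \cite{MMT} for Schr\"odinger equations. As in \cite{MMT}, we combine an almost monotonicity property with a variational principle.

\medskip

Let us describe the main idea. For repulsive forces, the integral of a convex function against the total mass is convex in time. This is used in \cite{W3}, in connection with the positive tensors of Serre \cite{Se}. For attractive forces, the second derivative of $\int(e\cdot x-bt)_+\,d\brho_t$ is only bounded below by minus the attraction across the plane $e\cdot x=bt$. This attraction is of order one when the plane cuts a galaxy. It is however $O((\eps t)^{-2}\log t)$ if every slab of width $r$ around the plane has mass $O(r/(\eps t))$.

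We select such a plane at each time by a maximization over the mass lying on one side of it, with a quadratic penalty of size $\eps$. The selected plane may jump, but the jumps of a maximizer can only improve convexity. The two errors, $\eps$ and $\eps^{-2}t^{-1}\log^2t$, balance for $\eps\simeq t^{-1/3}$. The idea of a convex function which does not see the inside of the clusters goes back to Graf \cite{Gr}. The construction below is of the same nature, but it does not require the number of particles to be finite.

\medskip

Several questions remain open. When $\cB>0$, we prove the convergence of the distribution of $x/t$, but not that of individual trajectories. We then only know that $\Lambda\ge\int|v|^2d\mu_\infty$, so that a vanishing mass might carry some energy to infinite speed. The law \eqref{hubble} holds in time average, and we say nothing of relaxation inside the wells. Finally, for $\alpha>0$ we do not claim that the solutions of Proposition \ref{prop:exist} are unique or conservative; Theorem \ref{thm:main} needs neither property.

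Section \ref{sec:main} contains the proof of Theorem \ref{thm:main}. After some preliminaries, we estimate the force across a plane in Subsection \ref{sub:force} and select the plane in Subsection \ref{sub:cut}. The almost monotone quantities are obtained in Subsection \ref{sub:mono}, and a local virial inequality in Subsection \ref{sub:virial}. Theorems \ref{thm:virial} and \ref{thm:multi} are proved in Section \ref{sec:energy}. Weak solutions are constructed in the Appendix.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\textbf{Notations.} We fix a weak solution. The letter $C$ denotes constants which depend only on $\alpha$ and on upper bounds for $M$, $\|f\|_{L^\infty}$, $\sup_t\tr\Pi_t(\R^3)$ and $\int|x|^2d\brho_0$. In Subsections \ref{sub:interp}, \ref{sub:force} and \ref{sub:cut}, they do not depend on the last quantity.

\subsection{Interpolation estimates}\label{sub:interp}

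The classical inequality $\rho\le C\|f\|_{L^\infty}^{2/5}(\int|v|^2f\,dv)^{3/5}$ gives $\|\rho(t)\|_{L^{5/3}}\le C$. By the inequalities of H\"older and Young, we deduce that for all $\ell>0$
\begin{equation}\label{short}
\sup_x\int_{|x-y|\le\ell}\frac{\rho(t,y)}{|x-y|}\,dy\le C\ell^{1/5},\qquad
\iint_{|x-y|\le\ell}\frac{\rho(t,x)\rho(t,y)}{|x-y|^2}\,dx\,dy\le C\ell^{2/5}.
\end{equation}
In particular $\cW(t)\le C$. The same computation shows that
\begin{equation}\label{WK}
\cW\le C'(1+\cK^{3/5}),
\end{equation}
where $C'$ depends only on $M$ and $\|f\|_{L^\infty}$.

\begin{lemma}\label{lem:wells}
Let $\delta>0$ and $r_\delta=3M/\delta$. There is $m_\delta>0$ such that $\brho_t(B(x,r_\delta))\ge m_\delta$ for all $t\ge0$ and $x\in\Omega_\delta(t)$.
\end{lemma}

\begin{proof}
If $\alpha>0$ and the ball contains $\xi(t)$, its mass is at least $\alpha$. Otherwise
\[
\delta<\phi(t,x)\le C\ell^{1/5}+\ell^{-1}\brho_t(B(x,r_\delta))+\delta/3,
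\]
and we choose $\ell$ so that $C\ell^{1/5}=\delta/3$.
\end{proof}

\subsection{First dynamical estimates}

We use \eqref{mass} with truncations of $1$ and of $|x|^2$. This shows that the mass is constant and, by the Cauchy--Schwarz inequality, that
\begin{equation}\label{Ibound}
I(t):=\frac12\int|x|^2d\brho_t\le C(1+t)^2 .
\end{equation}
Hence the measures $\mu_t$, $t\ge1/2$, have bounded second moments. By truncation and dominated convergence, \eqref{mass} and \eqref{mom} extend to $C^1$ functions such that $\nabla\psi$ grows at most linearly and $\nabla w$ is bounded. They also extend in the usual way to functions depending on time. Taking $w$ constant, we see that $\int x\,d\brho_t$ is affine in $t$. Taking $w=x$, we get the Lagrange--Jacobi identity
\begin{equation}\label{LJ}
I'(t)=\int x\cdot dj_t,\qquad I''(t)=\tr\Pi_t(\R^3)-\cW(t).
\end{equation}

From now on $e$ is a unit vector, and $s=1/t$. Let $\nu_s$ be the image of $\brho_t$ by $x\mapsto e\cdot x/t$. For $b\in\R$ we set
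\[
U(s,b)=\int_\R(y-b)_+\,d\nu_s(y),\qquad
N(s,b)=t^3\iint_{e\cdot x>tb>e\cdot x'}\frac{e\cdot(x-x')}{|x-x'|^3}\,d\brho_t(x)\,d\brho_t(x').
\]
Thus $t^{-3}N$ is the attraction across the plane $e\cdot x=tb$. The function $U$ is continuous in $s$, uniformly in $b$, and $\int y\,d\nu_s$ is affine in $s$.

\begin{lemma}\label{lem:plane}
(a) $N$ is continuous at each point $(s,b)$ such that $\nu_s(\{b\})=0$.

(b) Assume that $N\le A$ in a neighborhood of a segment $\{(s,b_0+b_1s):s_1\le s\le s_2\}$, $s_1>0$. Then $s\mapsto U(s,b_0+b_1s)+As^2/2$ is convex on $[s_1,s_2]$.
\end{lemma}

\begin{proof}
(a) Near such a point, the point mass (if any) stays at a positive distance from the plane. We cut off the kernel smoothly at a small distance $\ell$. By \eqref{short}, the short range part is $O(\ell^{2/5})$, locally uniformly. The long range part is continuous at $(s,b)$, because $\brho_t$ is narrowly continuous and does not charge the plane.

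(b) Let $z=e\cdot x-b_0t-b_1$, and let $\psi$ be a mollification of $z\mapsto z_+$, so that $\psi''$ is a probability density with small support. By \eqref{mass} and \eqref{mom},
\[
\frac{d^2}{dt^2}\int\psi(z)\,d\brho_t=\int\psi''(z)\,d\big(e\cdot\Pi_te-2b_0\,e\cdot j_t+b_0^2\,\brho_t\big)-t^{-3}\int_\R\psi''(r)\,N\big(s,b_0+(b_1+r)s\big)\,dr .
\]
The first term is nonnegative by \eqref{Pi}, so the right-hand side is at least $-At^{-3}$. For any function $u(t)$ we have $\frac{d^2}{ds^2}[s\,u(1/s)]=t^3u''(t)$. Therefore $s\int\psi(z)\,d\brho_{1/s}+As^2/2$ is convex. We conclude by letting $\psi(z)$ tend to $z_+$.
\end{proof}

\subsection{The force across a sparse plane}\label{sub:force}

Let $\eps\in(0,2]$. We say that $b$ is \emph{sparse} for $\nu_s$ if
\begin{equation}\label{sparse}
\nu_s([b-r,b+r])\le\frac{4r}{\eps}\qquad\text{for all }r>0 .
\end{equation}
The sparse points form a closed set $\Sigma_s$, which contains no atom of $\nu_s$.

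\begin{proposition}\label{prop:force}
For $t=1/s\ge1/2$ we have
\[
\sup_{b\in\Sigma_s}N(s,b)\le\frac{C}{\eps^2}\,t\log(2+t),\qquad
\int_{\Sigma_s}N(s,b)\,db\le\frac C\eps\,t\log(2+t).
\]
\end{proposition}

\begin{proof}
Let $\lambda=c_0\,\eps\,t^{-6}$, where $c_0=2^{-9}\min(\alpha,1)$ if $\alpha>0$ and $c_0=1$ otherwise. We write $N=N_1+N_2$, according to whether $|x-x'|\le\lambda t$ or not.

If $\alpha>0$ and $b\in\Sigma_s$, then $|e\cdot\xi(t)/t-b|\ge\eps\alpha/4>\lambda$. So the point mass does not contribute to $N_1$, and \eqref{short} gives $N_1\le Ct^3(\lambda t)^{2/5}\le Ct$. A given pair $(x,x')$ contributes to $N_1$ only for $b$ in an interval of length at most $\lambda\le C$. Hence $\int_{\Sigma_s}N_1\,db\le Ct$ as well.

The pairs in $N_2$ satisfy $2|x-x'|\ge\lambda t+|e\cdot x-tb|+|e\cdot x'-tb|$, so that
\[
N_2(s,b)\le4t\iint\frac{d\nu_s(y)\,d\nu_s(y')}{(\lambda+|y-b|+|y'-b|)^2}.
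\]
If $b\in\Sigma_s$ and $g\ge0$ is nonincreasing, the layer cake formula gives
\begin{equation}\label{cake}
\int g(|y-b|)\,d\nu_s(y)\le\frac4\eps\int_0^\infty g(r)\,dr .
\end{equation}
We apply this to the integral in $y'$, and obtain
\[
N_2(s,b)\le4t\int g_0(|y-b|)\,d\nu_s(y),\qquad g_0(r)=\min\Big\{\frac{4}{\eps(\lambda+r)},\frac{M}{(\lambda+r)^2}\Big\}.
\]
Splitting the integral at $r=\eps$, we find $\int_0^\infty g_0\le C\eps^{-1}\log(2+t)$. The first estimate follows from \eqref{cake}, and the second one from Fubini's theorem.
\end{proof}

\subsection{Selection of the plane}\label{sub:cut}

To avoid gaps in the support, we add to $\nu_s$ the standard Gaussian measure on $\R$. We call $\tnu_s$ the sum and $\tM=M+1$ its mass, and we set $\tU(s,b)=\int(y-b)_+d\tnu_s$. Then $\tU-U$ is a strictly convex function of $b$ alone. For $0<m<\tM$, let
\[
Y(s,m)=\min_{c\in\R}\,\big[\tU(s,c)+cm\big].
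\]
The minimum is reached at a unique point $y(s,m)$, characterized by $\tnu_s((y,\infty))\le m\le\tnu_s([y,\infty))$. This point depends continuously on $(s,m)$, and it goes from $+\infty$ to $-\infty$ monotonically as $m$ goes from $0$ to $\tM$. The function $Y(s,\cdot)$ is concave, has derivative $y(s,\cdot)$, and extends continuously to $[0,\tM]$. By duality,
\begin{equation}\label{dual}
\tU(s,c)=\max_{0\le m\le\tM}\,\big[Y(s,m)-cm\big],
\end{equation}
and the maximum is reached at $m=\tnu_s((c,\infty))$.

\begin{definition}
Let $p(m)=m(\tM-m)/2$. We set
\begin{align}
\Phi(s,b)&=\max_{0\le m\le\tM}\,\big[Y(s,m)-bm-\eps\,p(m)\big],\label{Phi}\\
S(s)&=\int_\R\Big[\Phi(s,b)-\mathbf 1_{b<0}\int(y-b)\,d\tnu_s(y)\Big]\,db.\label{S}
\end{align}
For each $(s,b)$ we choose a maximizer $m^*$ in \eqref{Phi}, and we set $c^*=c^*(s,b)=y(s,m^*)$.
\end{definition}

The maximizer lies in $(0,\tM)$, since $Y$ has infinite slopes at the endpoints. Therefore
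\begin{equation}\label{EL}
c^*=b+\eps\,(\tM/2-m^*).
\end{equation}

\begin{lemma}\label{lem:cut}
(a) The point $c^*(s,b)$ belongs to $\Sigma_s$, and $m^*=\tnu_s((c^*,\infty))$.

(b) If $b<b'$, then $c^*(s,b')-c^*(s,b)\ge b'-b$.

(c) Let $\Gamma(s)=\iint|y-y'|\,d\tnu_s(y)\,d\tnu_s(y')$. The integral \eqref{S} converges absolutely, and
\begin{equation}\label{compare}
0\le\tU-\Phi\le C\eps,\qquad \Big|S(s)-\frac12\int y^2\,d\tnu_s+\frac\eps4\,\Gamma(s)\Big|\le C\eps^2 .
\end{equation}
\end{lemma}

\begin{proof}
We omit $s$. (a) By \eqref{EL}, the maximality of $m^*$ reads
\[
Y(m)\le Y(m^*)+c^*(m-m^*)-\frac\eps2(m-m^*)^2 .
\]
Inserting this in \eqref{dual}, we get $\tU(c)\le Y(m^*)-cm^*+(c-c^*)^2/(2\eps)$, with equality at $c=c^*$. Hence
\[
\int\big(2r-|y-c^*|\big)_+\,d\tnu(y)=\tU(c^*+2r)+\tU(c^*-2r)-2\tU(c^*)\le\frac{4r^2}{\eps}.
\]
This implies \eqref{sparse}. In particular $c^*$ is not an atom, which gives the value of $m^*$.

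(b) Adding the two inequalities which express maximality at $b$ and at $b'$, we find $m^*(b)\ge m^*(b')$. We conclude by \eqref{EL}.

(c) Let $m(b)=\tnu((b,\infty))$. Testing \eqref{dual} with $m^*$ and \eqref{Phi} with $m(b)$, we obtain
\[
\eps\,p(m^*)\le\tU(b)-\Phi(b)\le\eps\,p(m(b)).
\]
This proves the first estimate. By (a) and \eqref{EL},
\[
|p(m(b))-p(m^*)|\le\frac{\tM}2\,\tnu\big([b-\eps\tM/2,\,b+\eps\tM/2]\big),
\]
and the integral in $b$ of the right-hand side is $\eps\tM^3/2$. The second estimate now follows from the identities
\[
\int p(m(b))\,db=\frac\Gamma4,\qquad \int\Big[\tU(b)-\mathbf 1_{b<0}\int(y-b)\,d\tnu\Big]db=\frac12\int y^2\,d\tnu .\qedhere
\]
\end{proof}

Let $G$ be defined on $(0,2]$ by $G''(s)=s^{-1}\log(2+1/s)$ and $G(2)=G'(2)=0$. It is decreasing, and
\begin{equation}\label{G}
0\le G(s')-G(s)\le Cs\log^2(2+1/s),\qquad 0<s'\le s\le2 .
\end{equation}
The next statement is the key to the whole paper.

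\begin{proposition}\label{prop:convex}
There is $C_1$, independent of $\eps$, $e$ and $b$, such that the functions
\[
s\mapsto\Phi(s,b)+C_1\eps^{-2}G(s)\qquad\text{and}\qquad s\mapsto S(s)+C_1\eps^{-1}G(s)
\]
are convex on $(0,2]$.
\end{proposition}

\begin{proof}
Fix $s\in(0,2)$ and $b$, with the corresponding $m^*$ and $c^*$. Let $c_\pm=y(s\pm h,m^*)$ and $\bar c=(c_++c_-)/2$. As $h\to0$, the segment joining $(s-h,c_-)$ to $(s+h,c_+)$ shrinks to $(s,c^*)$. By Lemmas \ref{lem:cut}(a) and \ref{lem:plane}(a), $N$ is continuous at this point. Lemma \ref{lem:plane}(b) and the convexity of $\tU-U$ give
\[
\tU(s+h,c_+)+\tU(s-h,c_-)\ge2\tU(s,\bar c)-\big(N(s,c^*)+o(1)\big)h^2 .
\]
Adding $2\bar c\,m^*$ to both sides, we deduce that
\[
Y(s+h,m^*)+Y(s-h,m^*)\ge2Y(s,m^*)-\big(N(s,c^*)+o(1)\big)h^2 .
\]
Since $m^*$ is a competitor in \eqref{Phi} at $s\pm h$, it follows that
\begin{equation}\label{second}
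\liminf_{h\to0}\frac{\Phi(s+h,b)+\Phi(s-h,b)-2\Phi(s,b)}{h^2}\ge-N\big(s,c^*(s,b)\big).
\end{equation}
By Proposition \ref{prop:force}, the right-hand side is at least $-C_1\eps^{-2}G''(s)$. A continuous function whose lower second symmetric derivative is everywhere nonnegative is convex. This proves the first assertion.

Let $S_B$ be the integral \eqref{S} restricted to $|b|\le B$. It is continuous, and the term subtracted from $\Phi$ is affine in $s$. By the first assertion, the quotients in \eqref{second} are bounded below, uniformly in $b$ and in small $h$. By Fatou's lemma, the lower second symmetric derivative of $S_B$ is at least $-\int_\R N(s,c^*(s,b))\,db$. By Lemma \ref{lem:cut}(a) and (b), the image of the Lebesgue measure by $c^*(s,\cdot)$ is at most the Lebesgue measure on $\Sigma_s$. Hence
\[
\int_\R N\big(s,c^*(s,b)\big)\,db\le\int_{\Sigma_s}N(s,c)\,dc\le C_1\eps^{-1}G''(s).
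\]
So $S_B+C_1\eps^{-1}G$ is convex, and we let $B\to\infty$.
\end{proof}

\subsection{Almost monotone quantities}\label{sub:mono}

\begin{proposition}\label{prop:mono}
Let $\omega(t)=t^{-1/3}\log t$. For $2\le t\le t'$, $|e|=1$ and $b\in\R$,
\begin{align}
\int(e\cdot q-b)_+\,d\mu_t(q)&\le\int(e\cdot q-b)_+\,d\mu_{t'}(q)+C\,\omega(t),\label{mono1}\\
\int|q|^2\,d\mu_t(q)&\le\int|q|^2\,d\mu_{t'}(q)+C\,\omega(t)^2.\label{mono2}
\end{align}
\end{proposition}

\begin{proof}
Let $s=1/t$, $s'=1/t'$ and $\eps=\omega(t)\in(0,2]$. The slope of a convex function between $s'$ and $s$ is at most its slope between $1$ and $2$. By \eqref{Ibound} and \eqref{compare}, $|\Phi(2,b)-\Phi(1,b)|$ and $|S(2)-S(1)|$ are bounded by $C$. Proposition \ref{prop:convex} and \eqref{G} then yield
\begin{align*}
\Phi(s,b)-\Phi(s',b)&\le Ct^{-1}+C\eps^{-2}t^{-1}\log^2t\le C\eps,\\
S(s)-S(s')&\le Ct^{-1}+C\eps^{-1}t^{-1}\log^2t\le C\eps^2 .
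\end{align*}
The first line and \eqref{compare} give \eqref{mono1}.

Adding \eqref{mono1} for $(e,b)$ and $(-e,-b)$, we get $\int|y-b|\,d\tnu_s\le\int|y-b|\,d\tnu_{s'}+C\eps$ for all $b$. We use this in each of the two variables of $\Gamma$, and find $\Gamma(s)\le\Gamma(s')+C\eps$. By \eqref{compare},
\[
\frac12\int y^2\,d(\nu_s-\nu_{s'})\le S(s)-S(s')+\frac\eps4\big(\Gamma(s)-\Gamma(s')\big)+C\eps^2\le C\eps^2 .
\]
Summing over an orthonormal basis, we obtain \eqref{mono2}.
\end{proof}

\subsection{A local virial inequality}\label{sub:virial}

For $t\ge1$ we introduce the measures
\[
k_t=\tr\Pi_t-2\,\frac xt\cdot j_t+\frac{|x|^2}{t^2}\,\brho_t,\qquad \hat\jmath_t=j_t-\frac xt\,\brho_t .
\]
Their total variations are bounded, and \eqref{Pi} gives $k_t\ge\int|v-x/t|^2\bar f_t(\cdot,dv)$. We now show that, on average, the wells contain an amount $\cW$ of the measure $k_t$.

\begin{proposition}\label{prop:local}
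For each $\sigma\in(0,1)$ there are $\delta>0$ and a continuous function $\Theta(t,x)\in[0,1]$ such that $\Theta(t,\cdot)\le1/2$ outside $\Omega_\delta(t)$ and
\[
\liminf_{T\to\infty}\frac1T\int_1^T\Big(\int\Theta\,dk_t-\cW(t)\Big)\,dt\ge-C\sigma .
\]
\end{proposition}

\begin{proof}
Let $r_\sigma$, $m_\sigma$ be as in Lemma \ref{lem:wells}, and $\beta=\sigma m_\sigma$. The parameter $R$ runs over the powers of $2$ larger than $2r_\sigma$. We write $\err_R$ for any quantity such that $\sum_R|\err_R|\le C_\sigma$, uniformly in the other variables. With $\chi_R(z)=\exp(-|z|^2/R^2)$, we set
\[
n_R=\beta+\chi_R*\brho_t,\qquad \Theta_R=1-\frac\beta{n_R},\qquad w_R(t,x)=\frac1{n_R(t,x)}\int(x-y)\,\chi_R(x-y)\,d\brho_t(y).
\]

\noindent\textbf{Step 1: the identity.} The functions $\zeta_R(z)=(|z|/R+|z|^2/R^2)\chi_R(z)$ satisfy $\sum_R\zeta_R\le C$. We differentiate $w_R$, using \eqref{mass} for the time derivative. Each term in which a derivative falls on $\chi_R$ is bounded by $C_\sigma\,\zeta_R*(\brho_t+|j_t|)$. Therefore
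\[
\nabla w_R=\Theta_R\,\mathrm{Id}+\err_R,\qquad \partial_tw_R=-\frac{\chi_R*j_t}{n_R}+\err_R .
\]
For a bounded kernel $K(x,y)$, let
\[
Q[K]=\iint K(x,y)\,\big(\tr\Pi_t(dx)\,\brho_t(dy)-j_t(dx)\cdot j_t(dy)\big).
\]
Setting $K_R(x,y)=\chi_R(x-y)/n_R(x)$, we deduce from \eqref{mom} that
\begin{equation}\label{locid}
\frac d{dt}\int w_R\cdot dj_t=Q[K_R]-\frac12\iint_{x\ne y}\Big(\int_0^1\Theta_R(y+\tau(x-y))\,d\tau\Big)\frac{d\brho_t(x)\,d\brho_t(y)}{|x-y|}+\err_R .
\end{equation}

\noindent\textbf{Step 2: the potential term.} The pairs such that $|x-y|>r_\sigma$ or $y\notin\Omega_\sigma(t)$ contribute at most $C\sigma$ to $\cW$. For the other pairs, Lemma \ref{lem:wells} gives $n_R\ge m_\sigma/3$ on the segment $[x,y]$, and hence $\Theta_R\ge1-3\sigma$ there. So the term subtracted in \eqref{locid} is at least $\cW(t)-C\sigma$.

\smallskip
\noindent\textbf{Step 3: the kinetic term.} The kernel $K'_R(x,y)=\chi_R(x-y)\,(n_R(x)n_R(y))^{-1/2}$ is symmetric and positive semidefinite. Since $|\nabla n_R|\le C/R$, we have $|K_R-K'_R|\le C_\sigma\zeta_R(x-y)$. By symmetry,
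\begin{align*}
Q[K'_R]={}&\iint K'_R\,\big(k_t(dx)\,\brho_t(dy)-\hat\jmath_t(dx)\cdot\hat\jmath_t(dy)\big)\\
&+\iint K'_R\,\Big(2\,\frac{x-y}t\cdot\hat\jmath_t(dx)+\frac{|x-y|^2}{2t^2}\,\brho_t(dx)\Big)\,\brho_t(dy).
\end{align*}
The second line is at most $C_{\sigma,R}/t$, and the term which is quadratic in $\hat\jmath_t$ has a favorable sign. Going back to $K_R$, we find
\[
Q[K_R]\le\int\Theta_R\,dk_t+\err_R+C_{\sigma,R}/t .
\]

\noindent\textbf{Step 4: conclusion.} Let $\Theta$ be the mean of $\Theta_R$ over the first $J$ values of $R$. We choose $J$ so large that the mean of the terms $|\err_R|$ is at most $\sigma$. For each $R$, the function $\int w_R\cdot dj_t$ is bounded in time, so the time average of \eqref{locid} tends to zero. Steps 2 and 3 then give the announced inequality. Finally $\chi_R(z)\le R/|z|$, so that $\Theta_R\le R\phi/\beta$. It suffices to take $\delta=\beta/(2R_J)$, where $R_J$ is the largest of the $J$ values.
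\end{proof}

\subsection{End of the proof of Theorem \ref{thm:main}}

In \eqref{mono1} and \eqref{mono2}, we take the lower limit as $t'\to\infty$ and then the upper limit as $t\to\infty$. This shows that both left-hand sides converge, and it gives \eqref{variance}. So (ii) holds.

The family $\mu_t$ has bounded second moments. It is therefore tight, and all its limit points give the same value to each integral $\int(e\cdot q-b)_+$. They have the same one-dimensional projections, hence they coincide. If $\alpha>0$, the curve $\xi(t)/t$ is continuous and bounded for $t\ge1$, and its limit points are atoms of $\mu_\infty$ of mass at least $\alpha$. They form a finite connected set, that is, a single point. This proves (i).

We turn to (iii). By Lemma \ref{lem:wells}, a subset of $\Omega_\delta(t)$ whose points are at mutual distances larger than $2r_\delta$ has at most $M/m_\delta$ elements. This gives the covering. Let $A_\delta$ be the set of atoms of $\mu_\infty$ of mass at least $m_\delta$. If $t_k\to\infty$ and $x_k\in\Omega_\delta(t_k)$, then $\mu_{t_k}(B(x_k/t_k,r_\delta/t_k))\ge m_\delta$. So the sequence $x_k/t_k$ is bounded and its limit points belong to $A_\delta$. This gives the inclusion.

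It remains to prove \eqref{hubble}. We know that $I(t)/t^2\to\Lambda/2$ and that $I''$ is bounded. We write $I(t+\tau t)-I(t)=\tau tI'(t)+O(\tau^2t^2)$, and let $t\to\infty$ and then $\tau\to0$. This yields
\begin{equation}\label{Iprime}
I'(t)/t\to\Lambda .
\end{equation}
By \eqref{LJ}, $k_t(\R^3)-\cW(t)=I''-2I'/t+2I/t^2$. The time average of this quantity tends to $\Lambda-2\Lambda+\Lambda=0$. Subtracting the inequality of Proposition \ref{prop:local}, we obtain
\[
\limsup_{T\to\infty}\frac1T\int_1^T\!\!\int(1-\Theta)\,dk_t\,dt\le C\sigma .
\]
Since $1-\Theta\ge1/2$ outside $\Omega_\delta(t)$ and $\sigma$ is arbitrary, \eqref{hubble} follows. \qed

\section{Proofs of Theorems \ref{thm:virial} and \ref{thm:multi}}\label{sec:energy}

\subsection{Localization of the energy}

For any measurable field $u(x)$, the map $(x,v)\mapsto(x,v-u(x))$ preserves the Lebesgue measure and the spatial densities. So \eqref{ground} implies
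\begin{equation}\label{ground2}
\frac12\iint|v-u(x)|^2F-\cW(F)\ge-c_*\Big(\iint F\Big)^{7/3}\qquad\text{if }0\le F\le1 .
\end{equation}

\begin{lemma}\label{lem:loc}
Let $0\le F_k\le1$ have bounded mass and kinetic energy, and let $t_k\to\infty$. Assume that the image of $F_k$ by $(x,v)\mapsto x/t_k$ converges narrowly to $\mu$. Let $(P_i)$ be a finite partition of $\R^3$ into Borel sets with $\mu$-negligible boundaries. Then
\begin{equation}\label{split}
\cW(F_k)=\sum_i\cW\big(F_k\mathbf 1_{x/t_k\in P_i}\big)+o(1),
\end{equation}
and for all measurable fields $u_k$,
\begin{equation}\label{lower}
\liminf_{k\to\infty}\Big[\frac12\iint|v-u_k(x)|^2F_k-\cW(F_k)\Big]\ge-c_*\sum_i\mu(P_i)^{7/3}.
\end{equation}
The last sum may be replaced by $\sum_v\mu(\{v\})^{7/3}$.
\end{lemma}

\begin{proof}
Let $0<\ell<r$. Let $b_k$ be the mass within distance $r$ of the boundaries of the sets $t_kP_i$; it tends to zero. By \eqref{short}, the interaction between different pieces is at most $C(\ell^{1/5}+b_k/\ell+1/r)$. This proves \eqref{split}, and \eqref{lower} follows from \eqref{ground2}.

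For the last assertion, let $\sigma>0$. We isolate the atoms of mass at least $\sigma$ in small balls, and we cut the complement into finitely many sets of mass at most $2\sigma$. These sets contribute $O(\sigma^{4/3})$. We let the radii of the balls, and then $\sigma$, tend to zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm:virial}}

For a conservative solution, \eqref{LJ} gives
\begin{equation}\label{cons}
I''=2\cH+\cW,\qquad \cE=\cH-\frac{I'}t+\frac I{t^2}.
\end{equation}
Together with \eqref{Iprime}, this proves \eqref{virialthm}, and hence $\cB\ge0$.

Assume that $\cB>0$. Since $\cW\ge-\cE$, we have $\liminf\cW\ge\cB$. If $\alpha>0$, we already know that $\mu_\infty$ has an atom. If $\alpha=0$, then $\cW\le\frac M2\sup\phi$. So for $\delta=\cB/M$ the set $\Omega_\delta(t)$ is nonempty for large $t$, and $A_\delta\ne\emptyset$. The bound on $\cB$ follows from Lemma \ref{lem:loc} with $F_k=f(t_k)$ and $u_k=x/t_k$.

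Assume now that $\cB=0$, that is $\Lambda=2\cH$. By \eqref{cons} and \eqref{variance},
\[
\int_0^t(t-\tau)\,\cW(\tau)\,d\tau=I(t)-\cH t^2-I'(0)\,t-I(0)\le C\,t^{4/3}\log^2t .
\]
Taking $t=2T$, we get \eqref{decay}. Next, \eqref{cons} gives $(t^2\cE)'=-t\,\cW\le0$, which is the identity of \cite{IR,Pe}. So $\cE(t)\le I(0)/t^2$, that is $k_t(\R^3)\le2\cW(t)+Ct^{-2}$. For a classical solution, $\frac d{dt}(X/t)=(V-X/t)/t$. Therefore, for $2\le t\le t'\le2t$,
\[
\Big\|\frac{X(t')}{t'}-\frac{X(t)}t\Big\|_{L^2(\bar f_0)}\le\Big(\frac1t\int_t^{2t}k_\tau(\R^3)\,d\tau\Big)^{1/2}\le C\,t^{-1/3}\log t .
\]
Summing over dyadic intervals, we obtain $V_\infty$ and the announced rate. Finally $\mu_\infty$ is the image of $\bar f_0$ by $V_\infty$, so that $\int|v|^2d\mu_\infty=\Lambda=2\cH$. \qed

\subsection{Proof of Theorem \ref{thm:multi}}

We argue by contradiction. Let $f^k$ be solutions which satisfy the assumptions at times $T_k$, with $\theta_0=\theta_k\to0$, and for which the first conclusion fails at times $t_k\ge T_k$. We omit the index $k$ on the objects attached to $f^k$, and $o(1)$ refers to $k\to\infty$. Let $\mu^0=\sum_jm_j\delta_{v_j}$.

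We apply \eqref{ground2} to $f_j$, with $u$ equal to its mean velocity. This shows that the mean velocity tends to $v_j$. Consequently
\begin{equation}\label{init}
\cH\le\sum_j\Big(\frac12m_j|v_j|^2-c_*m_j^{7/3}\Big)+o(1),\qquad \pi_j:=\iint(x-T_kv)\,f_j=o(T_k).
\end{equation}
By \eqref{WK}, the kinetic energies are uniformly bounded. Hence $I(t)\le Ct^2$ for $t\ge T_k$, and the constants of Subsections \ref{sub:force} and \ref{sub:cut} do not depend on $k$.

\medskip
\noindent\textbf{Step 1: almost monotonicity after the time $T_k$.} We claim that, uniformly for $T_k\le t\le t'$, $|e|=1$ and $b\in\R$,
\begin{equation}\label{monok}
U(1/t,b)\le U(1/t',b)+o(1),\qquad \frac{I(t)}{t^2}\le\frac{I(t')}{t'^2}+o(1).
\end{equation}
Fix $\eps\in(0,1]$ and let $s_0=1/T_k$. For large $k$, \eqref{sparse} shows that $c^*=c^*(s_0,b)$ is at distance larger than $\theta_k$ from each $e\cdot v_j$. So the plane $e\cdot x=T_kc^*$ does not meet the support of the solution at time $T_k$. Let $\mathcal J(b)=\{j:e\cdot v_j>c^*\}$. Along the characteristics we have $\frac d{ds}[sX(1/s)]=X-tV$. For $(s,c)$ close to $(s_0,c^*)$, the difference $\tU(s,c)-\tU(s_0,c)$ is therefore independent of $c$, and equal to
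\[
(s-s_0)\sum_{j\in\mathcal J(b)}e\cdot\pi_j+o(|s-s_0|)\qquad\text{as }s\to s_0 .
\]
The same expansion holds for $Y(s,m^*)-Y(s_0,m^*)$, because $y(s,m^*)\to c^*$. Using $m^*$ as a competitor in \eqref{Phi}, we see that the left derivative of $\Phi(\cdot,b)$ at $s_0$ is at most $\sum_{j\in\mathcal J(b)}e\cdot\pi_j=o(T_k)$.

By the first assertion of Proposition \ref{prop:convex}, the left difference quotients of $\Phi(\cdot,b)$ at $s_0$ exceed this bound by at most a quantity which vanishes with the step, uniformly in $b$. So the left derivative of $S_B$ at $s_0$ is at most
\[
\int_{-B}^B\Big(\sum_{j\in\mathcal J(b)}e\cdot\pi_j-\mathbf 1_{b<0}\sum_{j=1}^ne\cdot\pi_j\Big)\,db .
\]
By \eqref{EL}, the integrand vanishes outside a fixed bounded interval. So this integral is $o(T_k)$, uniformly in $B$.

The functions $\Phi+C_1\eps^{-2}G$ and $S_B+C_1\eps^{-1}G$ are convex, and $G'\le0$. Their slopes on $(0,s_0]$ are thus at most $o(T_k)$. By \eqref{G}, we get $\Phi(s,b)\le\Phi(s',b)+o(1)$ and $S(s)\le S(s')+o(1)$ for $s'\le s\le s_0$. We obtain \eqref{monok} from \eqref{compare}, letting $k\to\infty$ and then $\eps\to0$.

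\medskip
\noindent\textbf{Step 2: upper bound for the internal energy.} Let $a(\tau)=I(t)/t^2$, where $\tau=\log t\ge\log T_k$. By \eqref{cons}, $|a''|\le C$ and $\cE=\cH-a-a'$. If $a'(\tau)=-\kappa<0$, then $a(\tau+\kappa/C)\le a(\tau)-\kappa^2/(2C)$. So \eqref{monok} implies $a'\ge-o(1)$, and
\begin{equation}\label{upper0}
\cE(t_k)\le\cH-\frac12\int|q|^2\,d\mu_{t_k}+o(1).
\end{equation}
Up to a subsequence, $\mu_{t_k}$ converges narrowly to a measure $\mu$, with the same mass as $\mu^0$. Since $\mu_{T_k}\to\mu^0$, \eqref{monok} gives
\[
h_e(b):=\int(e\cdot q-b)_+\,d(\mu-\mu^0)\ge0\qquad\text{for all }e\text{ and }b .
\]
Letting $b\to-\infty$, we see that $\mu$ and $\mu^0$ have the same barycenter. It follows that, for every orthonormal basis $(e_1,e_2,e_3)$,
\[
D:=\frac12\int|q|^2\,d(\mu-\mu^0)=\sum_{i=1}^3\int_\R h_{e_i}(b)\,db .
\]
By \eqref{init} and \eqref{upper0},
\begin{equation}\label{upper}
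\limsup_{k\to\infty}\cE(t_k)\le-c_*\sum_jm_j^{7/3}-D .
\end{equation}

\noindent\textbf{Step 3: no mass is exchanged.} We order the numbers $y_j=e_0\cdot v_j$ increasingly, and set $h=h_{e_0}$. In each gap $(y_j,y_{j+1})$ we choose a point $b_j$, at distance at least $L/3$ from both ends, such that $\mu(\{e_0\cdot q=b_j\})=0$. On the gap, $h$ is convex and nonnegative. Therefore
\[
\big|(\mu-\mu^0)(\{e_0\cdot q>b_j\})\big|=|h'(b_j)|\le\frac{18}{L^2}\int_{y_j}^{y_{j+1}}h(b)\,db .
\]
The planes $e_0\cdot q=b_j$ divide $\R^3$ into $n$ slabs. Their masses $m'_j$ for $\mu$ satisfy $\sum_j|m'_j-m_j|\le36D/L^2$. We compare \eqref{upper} with \eqref{lower}, and use the value of $L$:
\[
D\le c_*\sum_j\big((m'_j)^{7/3}-m_j^{7/3}\big)\le\frac73\,c_*\Big(\sum_jm_j\Big)^{4/3}\,\frac{36D}{L^2}=\frac{84}{169}\,D .
\]
So $D=0$. Hence all the functions $h_e$ vanish, and $\mu=\mu^0$.

\medskip
\noindent\textbf{Step 4: conclusion.} Let $F_j$ be the restriction of $f(t_k)$ to $\{|x-t_kv_j|\le\theta t_k\}$. These sets are disjoint. Since $\mu=\mu^0$, we have $\iint F_j\to m_j$ and $\iint|x/t_k-v_j|^2F_j\to0$, and the remaining mass tends to zero. By \eqref{split} and \eqref{upper},
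\[
\sum_j\Big[\frac12\iint\Big|v-\frac x{t_k}\Big|^2F_j-\cW(F_j)+c_*m_j^{7/3}\Big]\le o(1).
\]
By \eqref{ground2}, each bracket is at least $-o(1)$, so each one tends to zero. Thus $F_j$ is a $\theta$-galaxy with parameters $(m_j,v_j)$ for large $k$. This is a contradiction, and the first conclusion is proved.

To obtain the atoms, we use the first conclusion with some $\theta'\le\theta$. We apply the last assertion of Lemma \ref{lem:loc} to the restrictions of $f(t)$ to $\{|x-tv_j|\le\theta't\}$, along a sequence $t\to\infty$, with $u_k=v_j$. If $\bar m$ is the largest mass of an atom of $\mu_\infty$ within distance $\theta'$ of $v_j$, we get
\[
c_*m_j^{7/3}-\theta'\le c_*\,\bar m^{4/3}(m_j+\theta').
\]
Hence $\bar m\ge m_j-\theta$ and $\bar m>0$ if $\theta'$ is small enough. \qed

\section{Appendix: existence of weak solutions}

\begin{proposition}\label{prop:exist}
Let $\alpha\ge0$ and $(\xi_0,\eta_0)\in\R^6$. Let $0\le f_0\in L^1\cap L^\infty(\R^6)$ satisfy $\iint(|x|^2+|v|^2)f_0<\infty$. Then there is a weak solution with these initial data.
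\end{proposition}

\begin{proof}
We follow the classical compactness method of \cite{Ar}. We replace $1/|x|$ by $V_n(x)=(|x|^2+n^{-2})^{-1/2}$. The Vlasov equation with the bounded Lipschitz kernel $\nabla V_n$ has a global solution for the measure datum $\bar f_0$, see \cite{Do}. This solution is transported by a flow which preserves the Lebesgue measure. So it has the form $\bar f^n=f^n+\alpha\delta_{(\xi^n,\eta^n)}$, with $\|f^n(t)\|_{L^p}=\|f_0\|_{L^p}$. It conserves the momentum and the regularized energy. It also satisfies \eqref{mass} and the regularized form of \eqref{mom}, with $\Pi^n=\int v\otimes v\,\bar f^n(\cdot,dv)$.

Since $V_n\le1/|x|$, \eqref{WK} bounds the kinetic energy uniformly in $n$ and $t$. Hence \eqref{short} and \eqref{Ibound} hold uniformly in $n$. The force is bounded in $L^1_{\rm loc}(\R^3)$ and $f^n$ is bounded, so the functions $t\mapsto\iint\psi f^n(t)$, $\psi\in C^1_c(\R^6)$, are Lipschitz uniformly in $n$. Along a subsequence, $f^n(t)$ converges narrowly for every $t$ to a narrowly continuous $f(t)$, and the first velocity moments converge as well. If $\alpha>0$, the conservation of $\alpha\eta^n+\iint vf^n$ shows that $\eta^n(t)$ converges boundedly to a continuous function $\eta(t)$. Then $\xi^n\to\xi\in C^1$. In all cases $\bar f^n_t\to\bar f_t$ narrowly for every $t$.

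We have $\nabla V_n-\nabla|x|^{-1}\to0$ in $L^1(\R^3)$. So the forces converge in $L^1_{\rm loc}(\R^3)$ for every $t$, and \eqref{VP} holds in the limit. After a further extraction, $\Pi^n$ converges weakly-$*$ in $L^\infty$ of time with values in measures. By lower semicontinuity, the limit satisfies \eqref{Pi} for almost every $t$. For the remaining times we define $\Pi_t$ by equality in \eqref{Pi}. In the last term of \eqref{mom}, the regularized integrand is bounded by $C/|x-y|$ and converges uniformly away from the diagonal. By \eqref{short}, this term passes to the limit. Thus \eqref{mass} and \eqref{mom} hold.
\end{proof}

\begin{remark}
Assume that $\alpha>0$ and that $\rho/|x-\xi|^2$ is integrable on $[0,T]\times\R^3$. Then \eqref{VP} may be tested against $v$. Subtracting the result from the conservation of total momentum, one recovers \eqref{ODE} on $[0,T]$.
\end{remark}

\end{document}
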